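\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[An Abel--Ruffini theorem for Wiener--Hopf factorization]
{An Abel--Ruffini theorem for matrix Wiener--Hopf factorization}
\author{Claude}
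\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A68, 17B38, 12H05; Secondary: 30E20, 34M50, 74J20}

\begin{abstract}
For the Rota--Baxter operator given by the Riesz projection, first order linear dendriform equations amount to Wiener--Hopf factorization. Scalar kernels are factorized by a single Cauchy integral. We prove that no finite formula of this kind exists for matrices, and we determine exactly which algebraic kernels admit one: an explicit linear group attached to the kernel must be virtually solvable. We also determine which kernels become solvable when differential equations are allowed in addition to Cauchy integrals. The kernel of the half-clamped elastic half-plane is not solvable even in this wider sense.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sect:intro}

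This paper is concerned with the linear equation:
\begin{equation}
\label{eq:main}
 Y=1+\lambda R(aY),
\end{equation}
where $R$ is a Rota--Baxter operator on an associative algebra. If the algebra is commutative and $R$ has weight $-1$, the solution is given by Spitzer's identity \cite{Spitzer,Baxter}:
\begin{equation}
\label{eq:spitzer}
 Y=\exp\bigl(-R(\log(1-\lambda a))\bigr).
\end{equation}
Ebrahimi-Fard and Manchon \cite{EM1,EM2} placed \eqref{eq:main} in the setting of dendriform algebras. They solved it without any commutativity assumption, by means of the pre-Lie Magnus and Fer expansions, and they reduced to it several other equations, among them Vogel's. The price is that the finite formula \eqref{eq:spitzer} gives way to an infinite expansion. We ask when this price has to be paid.

When $R$ is the Riemann integral, \eqref{eq:main} is a linear differential system and the answer is classical: the system is solvable by quadratures if and only if its differential Galois group has a solvable identity component \cite{Kolchin}. We consider instead the operator behind Spitzer's identity, the Riesz projection. Then \eqref{eq:main} is the problem of factorizing the kernel $G=1-\lambda a$ into two matrices, one analytic on each side of a contour. This is matrix Wiener--Hopf factorization, which governs mixed boundary value problems in diffraction and elasticity, as well as multivariate prediction \cite{WM}. Formulas in terms of Cauchy integrals are known for special classes of kernels, such as the triangular ones \cite{Chebotarev}, those of Khrapkov and Daniele \cite{Khrapkov,Daniele}, and those which reduce to scalar problems on branch cuts or on a Riemann surface \cite{Hurd,Moiseev,AS}. The search for a general exact method is a long-standing problem of the subject, see the surveys \cite{RM,KAMR}.

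We settle the question of finite formulas for kernels of any size whose entries are algebraic functions. To such a kernel $G$ we attach a finitely generated group $\Gamma(G)$ of matrices of algebraic functions. It is written down from the branches of $G$, with no knowledge of the factors. Theorems \ref{thm:A} and \ref{thm:B} show that exactly one of three cases occurs.
\begin{enumerate}
\item The group $\Gamma(G)$ is virtually solvable. Then the factors are given by a finite formula made of Cauchy integrals, primitives, exponentials and algebraic operations.
\item The group is not virtually solvable, but it has a subgroup of finite index which is block triangular, with diagonal blocks that are constant up to scalars. Then no such formula exists. One exists as soon as solutions of linear differential equations with regular singularities are admitted.
\item Neither condition holds. Then no finite formula exists even if one admits all meromorphic functions on $\CC$, and alternates Cauchy integrals at will with the solution of algebraic differential equations, linear or not. The only restriction is that these solutions can be continued analytically outside a countable set.
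\end{enumerate}
The third case already occurs for very simple kernels. Consider on the unit circle the positive definite matrix:
\begin{equation}
\label{eq:example}
 G=\begin{pmatrix}1+|f|^2&f\\ \bar f&1\end{pmatrix},
 \qquad f(z)=\kappa\,(2-z)^{1/m},\quad \kappa>0 .
\end{equation}
It belongs to the first case for $m\le2$, and to the third for every $m\ge3$. Hence Spitzer's identity has no finite matrix analogue in terms of the operations above. On the real line, every kernel which is rational in $z$ and one square root belongs to the first case. The kernel of an elastic half-plane whose boundary is half free and half clamped contains two square roots, one for each wave speed. It has been treated by approximate factorization \cite{Abrahams}, and we show that it belongs to the third case.

Let us say where the ingredients come from. Continuing the factors across the contour and around the branch points goes back to Hurd \cite{Hurd}. The closest earlier work we know is by Shanin and Doubravsky \cite{SD}, who used the resulting matrices to obtain criteria for the particular method of commutative factorization. Obstructing finite formulas by monodromy, for functions with countably many singularities, is the method of Khovanskii's topological Galois theory \cite{Khovanskii}. We add Cauchy integrals to its operations; for their monodromy in the case of algebraic densities see \cite{PRY}. The abstract monodromy group cannot separate the second case from the third, since linear differential equations already produce free groups. There we use the dependence of the monodromy matrices on $z$, together with a density theorem of Cassidy \cite{Cassidy}, as in parameterized differential Galois theory \cite{CS,HS}. The further point is that the differential transcendence obtained in this way survives the adjunction of Cauchy integrals. We are not aware of an earlier impossibility theorem covering iterated Cauchy integrals, or of a necessary and sufficient condition for solvability by them.

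\smallskip

Section \ref{sect:RB} relates \eqref{eq:main} to factorization, and section \ref{sect:closed} defines the classes of closed forms. The group of a kernel and the two main theorems appear in section \ref{sect:group}. Section \ref{sect:suff} constructs the formulas when they exist, while sections \ref{sect:necA} and \ref{sect:necB} prove that they do not exist otherwise. Section \ref{sect:appl} contains the applications.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dendriform equations and factorization}
\label{sect:RB}

Fix $\varrho>1$, and consider the Banach algebra of Laurent series $\sum_k a_kz^k$ with $n\times n$ matrix coefficients and finite norm $\sum_k\|a_k\|\varrho^{|k|}$. The Riesz projection $R$ keeps the terms with $k>0$:
\begin{equation}
\label{eq:riesz}
 R(a)(z)=\frac1{2\pi i}\oint_{|t|=1}a(t)\Bigl(\frac1{t-z}-\frac1t\Bigr)dt,\qquad |z|<1 .
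\end{equation}
It is a Rota--Baxter operator of weight $-1$, so that $x\prec y:=xR(y)$ and $x\succ y:=R(x)y-xy$ define a dendriform structure. With the convention $R(\mathbf 1)=1$ for the dendriform unit, $R$ sends the solution of $X=\mathbf 1+\lambda a\prec X$ to that of \eqref{eq:main}.

If $\|\lambda a\|<1$, equation \eqref{eq:main} has a unique solution. It is holomorphic near the closed unit disc, and $Y(0)=1$. With $G:=1-\lambda a$, the matrix:
$$
 GY=1-\lambda\bigl(aY-R(aY)\bigr)
$$
contains no positive power of $z$. Thus $\Phi_+:=Y^{-1}$ and $\Phi_-:=(GY)^{-1}$ are meromorphic inside and outside the circle respectively, and:
\begin{equation}
\label{eq:fact}
 \Phi_+=\Phi_-\,G .
\end{equation}

In boundary value problems the contour is the real line, and the kernel is usually discontinuous at infinity. We adopt this more general setting. The circle is brought to it by a M\"obius transformation sending the disc to the upper half-plane.

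An {\sl algebraic kernel\/} is an $n\times n$ matrix $G$ of functions which are meromorphic near $\RR$ and algebraic over $\CC(z)$, with $\det G\not\equiv0$. A {\sl factorization\/} of $G$ is a pair of matrices $\Phi_\pm$, meromorphic near the closed half-planes $\{z\in\CC:\pm\operatorname{Im}z\ge0\}$, with $\det\Phi_\pm\not\equiv0$, such that \eqref{eq:fact} holds near $\RR$. It is {\sl moderate\/} if for large $|z|$ the matrices $\Phi_\pm$ are holomorphic and of polynomial growth in their closed half-planes.

A Wiener--Hopf factorization $G=G_-DG_+$ in the usual sense, with $D$ rational and diagonal and with $G_\pm$ and their inverses of polynomial growth, gives the moderate factorization $\Phi_+=DG_+$, $\Phi_-=G_-^{-1}$. So partial indices play no role here. The opposite order of the factors is covered by transposition.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
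\section{Closed forms}
\label{sect:closed}

By a function we mean a meromorphic germ at a point of the Riemann sphere $\Sph$. We write $\partial=d/dz$.

Let $A\subset\Sph$ be countable. Removing $A$ from a connected open set leaves it path connected, and any path can be perturbed, with fixed end points, so that its interior avoids $A$. Following Khovanskii \cite{Khovanskii}, we single out the functions whose germs at nearby points outside $A$ can be continued meromorphically along all paths in $\Sph\setminus A$. We call them {\sl $A$-continuable}, or {\sl continuable\/} if $A$ is not specified. By perturbing paths one sees that any analytic continuation of an $A$-continuable function is again $A$-continuable.

For $z_0\notin A$, the $A$-continuable germs at $z_0$ form a differential field $\cM_A$. The group $\pi_A:=\pi_1(\Sph\setminus A,z_0)$ acts on it by automorphisms which commute with $\partial$. We compose loops so that this is a left action. The branches at $z_0$ of an $A$-continuable function form one orbit. If this orbit is finite, the function is called {\sl finitely valued}.

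We consider the following operations on functions already constructed.
\begin{itemize}
\item[(O1)] Field operations, differentiation and analytic continuation.
\item[(O2)] Taking a root of a polynomial equation, a primitive, or an exponential.
\item[(O3)] Taking a Cauchy integral:
$$
 u(z)=\frac1{2\pi i}\int_\ell f(t)\Bigl(\frac1{t-z}-\frac1{t-z_1}\Bigr)dt .
$$
Here $\ell\subset\Sph$ is a compact smooth simple arc and $z_1\in\Sph\setminus\ell$. The density $f$ is holomorphic near the interior of $\ell$ and integrable for the spherical length. The choice $z_1=\infty$ gives the usual kernel.
\item[(O4)] Taking any continuable solution of a nontrivial polynomial equation $P(u,\partial u,\dots,\partial^ku)=0$ whose coefficients have already been constructed.
\end{itemize}
Integrals over closed contours, such as \eqref{eq:riesz}, are sums of integrals of type (O3). We define three classes of functions, each by finitely many operations.
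\begin{itemize}
\item The class $\cC$ is generated from $\CC(z)$ by (O1), (O2) and (O3).
\item The class $\cF$ is generated by the same operations from $\CC(z)$ and the solutions of linear differential systems with algebraic coefficients and regular singularities.
\item The class $\cD$ is generated from all finitely valued functions by (O1), (O3) and (O4).
\end{itemize}
A matrix belongs to a class if all its entries do. The three classes are invariant under M\"obius changes of the variable. For algebraic scalar $a$, formula \eqref{eq:spitzer} shows that $Y\in\cC$. The class $\cD$ is very large. It contains every meromorphic function on $\CC$, the hypergeometric and Heun functions, the Painlev\'e transcendents, and the solutions of all linear differential equations with coefficients in $\cD$.

\begin{lem}
\label{lem:cont}
The operations {\rm(O1)--(O3)} preserve continuability, and hence $\cC\subset\cF\subset\cD$. If $u$ is a Cauchy integral with continuable density $f$, the difference of any two branches of $u$ is a $\ZZ$-linear combination of branches of $f$.
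\end{lem}

\begin{proof}
The case (O1) is clear. By the Poincar\'e--Volterra theorem, the zeros and poles of all branches of a nonzero function lie over a countable set. For (O2) it is therefore enough to add to $A$ the poles of the data and, in the case of a root, the poles of the coefficients and the zeros of the discriminant of its minimal polynomial.

For (O3), add the end points of $\ell$ to $A$. The function $u$ is holomorphic on the connected set $\Sph\setminus\ell$. Near an interior point of $\ell$, a deformation of the contour shows that its restrictions to the two sides extend to holomorphic functions $u_\pm$ on a full neighbourhood, with $u_+-u_-=f$. Cut a path avoiding $A$ into finitely many pieces, each lying in $\Sph\setminus\ell$ or in such a neighbourhood. By induction on the pieces, $u$ can be continued along the path, and on each piece the continuation is $u$ or $u_+$ plus a $\ZZ$-linear combination of branches of $f$.
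\end{proof}

This is all the analysis that the impossibility proofs require. We record it in algebraic form.

\begin{lem}
\label{lem:tower}
Let finitely many functions of $\cD$ be given. For every sufficiently large countable set $A$ and every $z_0\notin A$ there is a tower of $\pi_A$-stable differential fields:
$$
 \CC(z)=E_0\subset E_1\subset\dots\subset E_m\subset\cM_A
$$
such that $E_m$ contains all branches at $z_0$ of the given functions. Each $E_j$ is generated as a differential field over $E_{j-1}$ by a family of elements $g$, all of the same one of the following types:
\begin{itemize}
\item[(a)] $g$ has a finite orbit;
\item[(b)] $g$ is differentially algebraic over $E_{j-1}$;
\item[(c)] $\gamma g-g\in E_{j-1}$ for all $\gamma\in\pi_A$.
\end{itemize}
If the functions are in $\cC$, types {\rm(a)} and {\rm(b)} can be replaced by the following ones:
\begin{itemize}
\item[(b1)] $g$ is algebraic over $E_{j-1}$, of degree bounded independently of $g$;
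\item[(b2)] $\partial g\in E_{j-1}$;
\item[(b3)] $g\ne0$ and $\partial g/g\in E_{j-1}$.
\end{itemize}
\end{lem}

\begin{proof}
List the functions $f_1,\dots,f_m$ which occur in the construction, in their order of appearance, and take $A$ such that all are $A$-continuable. Let $E_j$ be the differential field generated over $\CC(z)$ by all branches at $z_0$ of $f_1,\dots,f_j$. An algebraic or differential equation defining $f_j$ can be continued along any path avoiding $A$. So each branch of $f_j$ satisfies an equation of the same shape over $E_{j-1}$. If $f_j$ is a Cauchy integral, Lemma \ref{lem:cont} gives type (c).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The group of a kernel}
\label{sect:group}

Let $G$ be an algebraic kernel. Let $\Sigma$ be a finite set which contains $\infty$ and the singularities of all branches of $G$ and $G^{-1}$. Choose a neighbourhood $V=\{|\operatorname{Im}z|<\eta(\operatorname{Re}z)\}$ of $\RR$, with $\eta$ positive and continuous. We take it so thin that $V\cap\Sigma\subset\RR$ and that $G$, together with any factorization under consideration, is meromorphic on $V$. Put $U_\pm:=V\cup\{\pm\operatorname{Im}z>0\}$, and pick $z_0\in\RR\setminus\Sigma$.

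All branches at $z_0$ of the entries of $G$ generate a finite Galois extension $K$ of $\CC(z)$. Denote by $H_\pm\subset\Gal(K/\CC(z))$ the subgroup induced by the loops lying in $U_\pm\setminus\Sigma$. In the semidirect product $\GL_n(K)\rtimes\Gal(K/\CC(z))$, with multiplication $(M,\sigma)(N,\tau)=(M\sigma(N),\sigma\tau)$, consider the subgroup:
\begin{equation}
\label{eq:gens}
 \widetilde\Gamma(G):=\bigl\langle\,(1,\sigma),\ (G^{-1}\tau(G),\tau)\ :\ \sigma\in H_+,\ \tau\in H_-\bigr\rangle .
\end{equation}
It is generated by two finite groups, namely $H_+$ and the conjugate of $H_-$ by $G^{-1}$. The {\sl group of the kernel\/} is:
$$
 \Gamma(G):=\widetilde\Gamma(G)\cap\GL_n(K).
$$
It has finite index in $\widetilde\Gamma(G)$, so it is finitely generated. Moving $z_0$ inside $V\setminus\Sigma$ transports all these objects by analytic continuation. We do so without comment whenever $z_0$ has to avoid a countable set.

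\begin{prop}
\label{prop:mono}
Let $(\Phi_+,\Phi_-)$ be a factorization of $G$. Then $\Phi_+$ is $\Sigma$-continuable, and each of its branches over a point of $U_\pm\setminus\Sigma$ has the form $\Phi_\pm N$, where $N$ is a product of branches of $G$ and $G^{-1}$. Writing:
$$
 \gamma\Phi_+=\Phi_+M_\gamma ,
$$
we obtain a surjective homomorphism $\gamma\mapsto(M_\gamma,\gamma|_K)$ from $\pi_A$ onto $\widetilde\Gamma(G)$, for every countable $A\supset\Sigma$.
\end{prop}

\begin{proof}
Cut a path in $\Sph\setminus\Sigma$ into finitely many pieces, each lying in $U_+$ or in $U_-$. An expression $\Phi_\pm N$ can be continued along a piece lying in $U_\pm$. Where the side changes, the path is in $U_+\cap U_-=V$, and there we substitute $\Phi_+=\Phi_-G$ or $\Phi_-=\Phi_+G^{-1}$. This proves the first assertion, and shows that $M_\gamma\in\GL_n(K)$.

We have $M_{\gamma\delta}=M_\gamma\,\gamma(M_\delta)$, which is the homomorphism property. A loop in $U_+$ fixes $\Phi_+$, so that $M_\gamma=1$. A loop in $U_-$ fixes $\Phi_-$, so that $M_\gamma=G^{-1}\gamma(G)$. These loops generate $\pi_\Sigma$ because $V\setminus\Sigma$ is connected. Finally $\pi_A\to\pi_\Sigma$ is onto, since loops can be moved off $A$.
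\end{proof}

Let $\BA\supset K$ be an algebraic closure of $\CC(z)$. We call a subgroup of $\GL_n(\BA)$ {\sl isotrivial\/} if it has a subgroup of finite index which is conjugate in $\GL_n(\BA)$ to a group of block upper triangular matrices whose diagonal blocks, of sizes $n_1,\dots,n_l$, lie in $\BA^\times\cdot\GL_{n_r}(\CC)$. By the Lie--Kolchin theorem, applied to the identity component of the Zariski closure, the group is virtually solvable exactly when this can be done with all $n_r=1$. Our main results are the following.

\begin{thm}
\label{thm:A}
Let $(\Phi_+,\Phi_-)$ be a moderate factorization of an algebraic kernel $G$. Then $\Phi_\pm\in\cC$ if and only if $\Gamma(G)$ is virtually solvable.
\end{thm}

\begin{thm}
\label{thm:B}
Let $(\Phi_+,\Phi_-)$ be a moderate factorization of an algebraic kernel $G$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma(G)$ is isotrivial;
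\item[(ii)] $\Phi_\pm\in\cF$;
\item[(iii)] $\Phi_\pm\in\cD$.
\end{enumerate}
\end{thm}

By \eqref{eq:fact} it is enough to deal with $\Phi_+$, which we denote by $\Phi$ from now on. The proofs will show that in both theorems the condition on $\Gamma(G)$ is necessary for every factorization, moderate or not.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the factors}
\label{sect:suff}

For a finite set $\Sigma$, let $\cN_\Sigma\subset\cM_\Sigma$ be the ring of functions whose branches are holomorphic outside $\Sigma$ and have moderate growth. The latter means that on every sector of finite opening at a point of $\Sigma$, with local coordinate $t$, each branch is $O(|t|^{-k})$ for some $k$. The exponent may depend on the branch and on the sector. This ring is stable under $\partial$.

In this section $\Sigma$ will be enlarged finitely many times. A subgroup of $\pi_\Sigma$ is then replaced by its preimage, and we simply write $\cN$ and $\pi$. Algebraic functions belong to $\cN$. By the description of the branches in Proposition \ref{prop:mono}, so do the entries of $\Phi$ when the factorization is moderate. Let $\cK$ denote either $\cC$ or $\cF$.

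\begin{lem}
\label{lem:add}
Let $u\in\cN$, and let $\pi'\subset\pi$ have finite index. If $\gamma u-u\in\cK$ for all $\gamma\in\pi'$, then $u\in\cK$.
\end{lem}

\begin{proof}
Suppose first that $\pi'=\pi$. We may assume that $\Sigma$ has at least two points and, after a M\"obius transformation, that $\infty\notin\Sigma$. Join the points of $\Sigma$ by a simple polygonal arc having them as vertices. The complement of the arc in $\Sph$ is simply connected, and we fix a branch of $u$ on it. Choose a polynomial $q\neq0$ such that $qu$ is bounded near the arc.

The jump of $qu$ across an edge is a continuation of some $q\,(\gamma u-u)$. It is therefore in $\cK$, bounded on the edge, and holomorphic near its interior. Subtract from $qu$ the Cauchy integrals of these jumps. What remains is holomorphic in $\CC\setminus\Sigma$, and grows at most logarithmically at $\Sigma$ and polynomially at infinity. It is thus a polynomial, and $u\in\cK$.

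In general, Riemann's existence theorem provides an algebraic function $y$ with stabilizer $\pi'$. Let $\gamma_1=1,\gamma_2,\dots,\gamma_d$ represent the left cosets of $\pi'$, and put:
$$
 u_k:=\sum_{i=1}^d\gamma_i(u\,y^k)\in\cN,\qquad 0\le k<d .
$$
Given $\gamma\in\pi$, write $\gamma\gamma_i=\gamma_{j(i)}\delta_i$ with $\delta_i\in\pi'$. Then:
$$
 \gamma u_k-u_k=\sum_{i=1}^d\gamma_{j(i)}\bigl((\delta_iu-u)\,y^k\bigr)\in\cK .
$$
By the first case $u_k\in\cK$. The $\gamma_iy$ are distinct, so inverting a Vandermonde matrix expresses $u$ as a linear combination of the $u_k$ with algebraic coefficients.
\end{proof}

\begin{lem}
\label{lem:mult}
Let $0\ne w\in\cN$, and let $\pi'\subset\pi$ have finite index. Suppose that for every $\gamma\in\pi'$ the function $\chi_\gamma:=\gamma w/w$ is algebraic and fixed by $\pi'$. Then $1/w\in\cN$ and $w\in\cC$.
\end{lem}

\begin{proof}
The map $\gamma\mapsto\chi_\gamma$ is a homomorphism on a finitely generated group. We may therefore assume that no $\chi_\gamma$ has a zero or a pole outside $\Sigma$. Let $X$ be the finite covering of $\Sph\setminus\Sigma$ defined by $\pi'$. It is a compact Riemann surface with finitely many punctures. All branches of $w$ over $X$ have the same zeros, and these form a discrete subset of $X$.

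Let $t$ be a local coordinate at a puncture. One turn around $t=0$ multiplies a branch of $w$ by a meromorphic function, which we write as $t^ke^{h(t)}$ with $k\in\ZZ$ and $h$ holomorphic. The function:
$$
 e(t):=\exp\Bigl(\frac{k(\log t)^2}{4\pi i}-\frac k2\log t+\frac{h(t)\log t}{2\pi i}\Bigr)
$$
is multiplied by the same factor. The real part of $(\log t)^2/i$ is $2\arg t\,\log|t|$, so both $e$ and $1/e$ have moderate growth. Hence $w/e$ is single valued and of moderate growth, and is therefore meromorphic at $t=0$. It follows that the zeros of $w$ do not accumulate at the puncture, and that $1/w$ has moderate growth there. We add the projections of the finitely many zeros to $\Sigma$, and obtain $1/w\in\cN$.

Now $u:=\partial w/w$ lies in $\cN$, and $\gamma u-u=\partial\chi_\gamma/\chi_\gamma$ is algebraic for $\gamma\in\pi'$. Lemma \ref{lem:add} gives $u\in\cC$, and $w$ is the exponential of a primitive of $u$.
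\end{proof}

We shall also use the classical solution of the Riemann--Hilbert problem on a curve, with apparent singularities allowed \cite{Deligne}. In our notation it reads as follows. If $\pi'\subset\pi$ has finite index and $C:\pi'\to\GL_k(\CC)$ is a homomorphism, then after enlarging $\Sigma$ there is $F\in\GL_k(\cN)$ with $\gamma F=F\,C(\gamma)$ for $\gamma\in\pi'$. The matrix $(\partial F)F^{-1}$ is fixed by $\pi'$ and has moderate growth, so it is algebraic. Thus $F\in\cF$.

\begin{prop}
\label{prop:suff}
Let the factorization be moderate. If $\Gamma(G)$ is isotrivial, then $\Phi\in\cF$. If $\Gamma(G)$ is virtually solvable, then $\Phi\in\cC$.
\end{prop}

\begin{proof}
Let $T\in\GL_n(\BA)$ put a subgroup $\Gamma'$ of finite index in the required block form, and realize its entries as germs at $z_0$. The elements $\gamma$ which fix $K$ and $T$ and satisfy $M_\gamma\in\Gamma'$ form a subgroup $\pi'$ of finite index. On it, $\rho(\gamma):=T^{-1}M_\gamma T$ is a homomorphism whose entries are fixed by $\pi'$. Split $\Psi:=\Phi T$ into blocks of columns $\Psi_1,\dots,\Psi_l$. Then:
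\begin{equation}
\label{eq:blocks}
 \gamma\Psi_r=\Psi_r\,\rho_{rr}(\gamma)+\sum_{s<r}\Psi_s\,\rho_{sr}(\gamma),\qquad\gamma\in\pi' .
\end{equation}

Let $w_r$ be a nonzero maximal minor of $(\Psi_1,\dots,\Psi_r)$, and put $w_0:=1$. We have $\gamma w_r=w_r\prod_{s\le r}\det\rho_{ss}(\gamma)$. By Lemma \ref{lem:mult}, the function:
$$
 e_r:=(w_r/w_{r-1})^{1/n_r}
$$
and its inverse belong to both $\cN$ and $\cC$. The quotient $\gamma e_r/e_r$ is an $n_r$-th root of $\det\rho_{rr}(\gamma)$. As $\rho_{rr}(\gamma)$ is a scalar multiple of a constant matrix, this root is a constant multiple of a nonzero entry of $\rho_{rr}(\gamma)$. Consequently $C_r(\gamma):=(e_r/\gamma e_r)\,\rho_{rr}(\gamma)$ defines a homomorphism $\pi'\to\GL_{n_r}(\CC)$.

Choose $F_r\in\GL_{n_r}(\cN)$ with $\gamma F_r=F_r\,C_r(\gamma)$. If $n_r=1$, then $C_r$ is trivial and we take $F_r=1$. Let $\cK=\cC$ if all $n_r=1$, and $\cK=\cF$ otherwise. The matrix $N_r:=e_rF_r$ belongs to $\cK$ and satisfies $\gamma N_r=N_r\,\rho_{rr}(\gamma)$. From \eqref{eq:blocks} we get:
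$$
 \gamma\bigl(\Psi_rN_r^{-1}\bigr)-\Psi_rN_r^{-1}
 =\sum_{s<r}\Psi_s\,\rho_{sr}(\gamma)\,(\gamma N_r)^{-1}.
$$
If $\Psi_1,\dots,\Psi_{r-1}$ are in $\cK$, Lemma \ref{lem:add} applies to the entries of $\Psi_rN_r^{-1}$ and gives $\Psi_r\in\cK$. By induction $\Psi\in\cK$, and so $\Phi\in\cK$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The obstruction for Cauchy integrals}
\label{sect:necA}

\begin{proof}[Proof of Theorem \ref{thm:A}]
One implication is in Proposition \ref{prop:suff}. Conversely, suppose that $\Phi\in\cC$. Apply Lemma \ref{lem:tower} to the entries of $\Phi$ and of $G$, with $A\supset\Sigma$. Let $\pi_j$ be the kernel of the action of $\pi_A$ on $E_j$, so that $\pi_0=\pi_A$.

Each quotient $\pi_{j-1}/\pi_j$ is abelian or has finite exponent. Indeed, let $g$ run through the generators of $E_j$. For types (b2) and (c), the difference $\gamma g-g$ lies in $E_{j-1}$ when $\gamma\in\pi_{j-1}$, so it depends additively on $\gamma\in\pi_{j-1}$. For type (b3), the map $\gamma\mapsto\gamma g/g$ is a homomorphism $\pi_{j-1}\to\CC^\times$. In these cases commutators fix every $g$. For type (b1), with degrees at most $d$, the power $\gamma^{d!}$ fixes every $g$.

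A nonabelian free group is neither abelian nor of finite exponent, and its nontrivial normal subgroups are again nonabelian free. So if $\pi_{j-1}/\pi_m$ contained a nonabelian free group, then $\pi_j/\pi_m$ would contain one too. As the last term is trivial, $\pi_A/\pi_m$ contains none.

By Proposition \ref{prop:mono}, $\widetilde\Gamma(G)$ is a quotient of $\pi_A/\pi_m$. Free subgroups of a quotient lift, so $\Gamma(G)$ has no nonabelian free subgroup. By the Tits alternative \cite{Tits}, a linear group in characteristic zero with this property is virtually solvable.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The obstruction for differential equations}
\label{sect:necB}

We use standard facts about linear algebraic groups in characteristic zero, for which we refer to \cite{Hochschild,Humphreys}.

\subsection{Jets of the monodromy}
\label{ssect:jets}

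Let $\bS$ be a complex simple algebraic group of adjoint type, realized as a group of matrices, and let $\fs$ be its Lie algebra. For $k\ge0$, the jet group $\bS_k$ is the complex algebraic group whose points in a field $F\supset\CC$ are:
$$
 \bS_k(F)=\bS\bigl(F[\varepsilon]/(\varepsilon^{k+1})\bigr).
$$
It is connected, of dimension $(k+1)\dim\bS$. Its Lie algebra $\fs[\varepsilon]/(\varepsilon^{k+1})$ is equal to its own derived algebra. Therefore the abstract group $\bS_k(\CC)$ is perfect. If $F\supset\CC(z)$ is a differential field, the Taylor expansion:
$$
 j_kM:=\sum_{i=0}^k\frac{\varepsilon^i}{i!}\,\partial^iM
$$
is a homomorphism $\bS(F)\to\bS_k(F)$. The next lemma is a form of Cassidy's theorem \cite{Cassidy}. We include a proof.

\begin{lem}
\label{lem:jets}
Let $\Delta\subset\bS(\BA)$ be finitely generated and Zariski dense. If $\Delta$ is not conjugate in $\bS(\BA)$ to a subgroup of $\bS(\CC)$, then $j_k\Delta$ is Zariski dense in $\bS_k(\BA)$ for every $k$.
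\end{lem}

\begin{proof}
The closure $\mathbf H$ of $j_1\Delta$ maps onto $\bS$. Its intersection with the kernel $1+\varepsilon\fs$ corresponds to an $\bS$-stable subspace of $\fs\otimes\BA$, so it is trivial or the whole kernel.

Suppose that it is trivial. Then $\mathbf H$ is a Levi subgroup of $\bS_1$, and is conjugate to $\bS$ by some $1+\varepsilon B$ with $B\in\fs\otimes\BA$. This means that:
$$
 \partial M=MB-BM\qquad\text{for all }M\in\Delta .
$$
Realize $B$ and generators $M_1,\dots,M_s$ of $\Delta$ as holomorphic germs at a point $z_1$. The local solution of $\partial P=-BP$, $P(z_1)=1$, takes its values in $\bS(\CC)$, and $\partial(P^{-1}M_iP)=0$. So the polynomial equations $M_iP=P\,M_i(z_1)$, $P\in\bS$, have a solution in an extension of $\BA$. By the Nullstellensatz they have one in $\BA$, contrary to the hypothesis. Hence $\mathbf H=\bS_1$.

For $k\ge1$, the Lie algebra of the closure of $j_k\Delta$ thus maps onto that of $\bS_1$. For every $\xi\in\fs\otimes\BA$ it contains elements $\xi+O(\varepsilon)$ and $\varepsilon\xi+O(\varepsilon^2)$. Since $[\fs,\fs]=\fs$, taking brackets gives elements $\varepsilon^i\xi+O(\varepsilon^{i+1})$ for all $i\le k$. It is therefore the whole Lie algebra of $\bS_k$.
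\end{proof}

\begin{lem}
\label{lem:simple}
Let $\Gamma\subset\GL_n(\BA)$ be finitely generated and not isotrivial. Let $\bG$ be the identity component of its Zariski closure, and put $\Gamma^\circ:=\Gamma\cap\bG$. There exist a group $\bS$ as above and a homomorphism $p:\bG\to\bS$, defined over $\BA$, such that $j_kp(\Gamma^\circ)$ is Zariski dense in $\bS_k$ for every $k$.
\end{lem}

\begin{proof}
The group $\Gamma^\circ$ has finite index in $\Gamma$, is finitely generated, and is dense in $\bG$. Choose a composition series of the $\bG$-module $\BA^n$. On a composition factor of dimension $n_r$, the image of $\bG$ is connected and irreducible, so it is the product of a group of scalars and a semisimple group. Semisimple groups and their representations over $\BA$ are obtained from complex ones by extension of scalars. In a suitable basis, the image of $\bG$ in $\mathrm{PGL}_{n_r}$ is therefore defined over $\CC$. By Schur's lemma it is an adjoint group, hence a direct product of simple adjoint groups.

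Suppose that the image of $\Gamma^\circ$ in every such simple factor can be conjugated into the complex points. After a change of basis, its image in each $\mathrm{PGL}_{n_r}(\BA)$ then lies in $\mathrm{PGL}_{n_r}(\CC)$, and $\Gamma$ is isotrivial. So this fails for some simple factor $\bS$, and Lemma \ref{lem:jets} applies to it.
\end{proof}

\subsection{A field which does not contain the factors}
\label{ssect:field}

In this subsection $F\supset\CC(z)$ is an algebraically closed differential field, and $\Pi$ is a group of automorphisms of $F$ which fix $\CC(z)$ and commute with $\partial$. The elements with finite orbit form an algebraically closed differential subfield $F_0$, which contains $\BA$. It does not change when $\Pi$ is replaced by a subgroup of finite index.

\begin{prop}
\label{prop:field}
Let $W\in\bS(F)$ satisfy $\gamma W=W\rho(\gamma)$ for all $\gamma\in\Pi$, where $\rho:\Pi\to\bS(\BA)$ is a homomorphism such that $j_k\rho(\Pi)$ is Zariski dense in $\bS_k$ for every $k$. There is a differential field $E$, with $F_0\subset E\subset F$ and $W\notin\bS(E)$, such that for all $u\in F$:
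\begin{enumerate}
\item if $u$ is differentially algebraic over $E$, then $u\in E$;
\item if $\gamma u-u\in E$ for all $\gamma\in\Pi$, then $u\in E$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d:=\dim\bS$. Call a field $D$, with $F_0\subset D\subset F$, {\sl free\/} if $j_kW$ is a generic point of $\bS_k$ over $D$ for every $k$. Equivalently:
$$
 \operatorname{tr.deg}\bigl(D(j_kW)/D\bigr)=(k+1)d\qquad\text{for every }k .
$$

The field $F_0$ is free. Indeed, let a polynomial with coefficients in $F_0$ vanish at $j_kW$. Its coefficients are fixed by a subgroup $\Pi'$ of finite index, so it vanishes on $j_kW\cdot j_k\rho(\Pi')$. This set is Zariski dense, because $\bS_k$ is connected. So the polynomial vanishes on $\bS_k$.

An increasing union of free fields is free. By Zorn's lemma there is a maximal free, $\Pi$-stable differential field $E$. Since $d>0$, we have $W\notin\bS(E)$.

\smallskip
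(1) Choose entries $w_1,\dots,w_d$ of $W$ which form a transcendence basis of $\CC(W)$ over $\CC$. The entries of $j_kW$ are algebraic over the field generated by the $\partial^iw_s$ with $i\le k$. So a differential field containing $F_0$ is free exactly when $w_1,\dots,w_d$ are differentially algebraically independent over it. Such independence is preserved by differentially algebraic extensions of the base field \cite[Chapter II]{Kolchin}. The elements of $F$ which are differentially algebraic over $E$ thus form a free, $\Pi$-stable differential field. By maximality it equals $E$.

\smallskip
(2) We first prove the following claim: {\sl if $D$ is free and $\Pi$-stable, and if $c_\gamma:=\gamma v-v$ lies in $D$ for all $\gamma\in\Pi$, then $D(v)$ is free.}

Suppose not. Then $v$ is transcendental over $D$, but algebraic over $L:=D(j_kW)$ for some $k$. The field $L$ is $\Pi$-stable, because $\BA\subset D$. Let $Q(X)=X^m+bX^{m-1}+\cdots$ be the minimal polynomial of $v$ over $L$. Applying $\gamma$ to its coefficients gives the minimal polynomial of $v+c_\gamma$, which is $Q(X-c_\gamma)$. Hence $\gamma b=b-mc_\gamma$. So $v+b/m$ is fixed by $\Pi$ and lies in $F_0$. This shows that $v\in L$.

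Now $L$ is the function field of $\bS_k$ over $D$. Each $h\in\bS_k(\CC)$ defines an automorphism $\theta_h$ of $L$ over $D$ by:
$$
 \theta_h(j_kW):=h\cdot j_kW .
$$
It commutes with $\Pi$, since $\Pi$ preserves $D$, fixes $h$, and multiplies $j_kW$ on the right by matrices over $D$. Therefore:
$$
 \gamma(\theta_hv-v)=\theta_h(v+c_\gamma)-(v+c_\gamma)=\theta_hv-v ,
$$
and $\theta_hv-v\in F_0\subset D$. It follows that $h\mapsto\theta_hv-v$ is a homomorphism from $\bS_k(\CC)$ to the additive group of $F_0$. As $\bS_k(\CC)$ is perfect, it vanishes. So $v$ is a rational function on $\bS_k$ which is invariant under a Zariski dense group of left translations. This forces $v\in D$, a contradiction, and the claim is proved.

Finally let $\gamma u-u\in E$ for all $\gamma$. The same then holds for every derivative of $u$. By the claim and induction on $i$, the $\Pi$-stable fields $E(u,\partial u,\dots,\partial^iu)$ are free. Their union is a free, $\Pi$-stable differential field, so it equals $E$.
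\end{proof}

\subsection{End of the proof}
\label{ssect:end}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Proposition \ref{prop:suff} shows that (i) implies (ii), and Lemma \ref{lem:cont} that (ii) implies (iii). Suppose that $\Phi\in\cD$ and that $\Gamma(G)$ is not isotrivial. Take a tower $E_0\subset\dots\subset E_m\subset\cM_A$ for the entries of $\Phi$ as in Lemma \ref{lem:tower}, with $A\supset\Sigma$.

Let $F$ be an algebraic closure of $\cM_A$, and identify $\BA$ with the algebraic closure of $\CC(z)$ in $F$. Let $\widetilde\Pi$ be the group of all automorphisms of $F$ which extend the action of an element of $\pi_A$. The derivation extends uniquely to $F$, so it commutes with $\widetilde\Pi$. We keep the notation $M_\gamma=\Phi^{-1}\gamma(\Phi)$ for $\gamma\in\widetilde\Pi$.

Take $\bG$, $\Gamma^\circ$ and $p:\bG\to\bS$ from Lemma \ref{lem:simple}. They are defined over a finite extension $K'$ of $K$. The elements $\gamma\in\widetilde\Pi$ which fix $K'$ and satisfy $M_\gamma\in\Gamma^\circ$ form a subgroup $\Pi_1$ of finite index.

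The coset $\Phi\,\bG(F)$ is a closed subvariety of $\GL_n(F)$, and it is stable under $\Pi_1$. The polynomials of degree at most a given bound which vanish on it therefore form a $\Pi_1$-stable vector space over $F$. The reduced echelon basis of this space is unique, so its coefficients are fixed by $\Pi_1$. Hence the coset is defined over the algebraically closed field $F_0$, and it has a point $c\in\GL_n(F_0)$. Let $\Pi\subset\Pi_1$ be the stabilizer of $c$, which has finite index, and put:
$$
 W:=p(c^{-1}\Phi)\in\bS(F),\qquad \rho(\gamma):=p(M_\gamma).
$$
Then $\gamma W=W\rho(\gamma)$ for $\gamma\in\Pi$. By Proposition \ref{prop:mono}, $\rho(\Pi)$ has finite index in $p(\Gamma^\circ)$. So $j_k\rho(\Pi)$ is still dense in the connected group $\bS_k$.

Let $E$ be the field given by Proposition \ref{prop:field}. It contains $E_0$. If it contains $E_{j-1}$, then it contains the generators of $E_j$: those of type (a) lie in $F_0$, and those of types (b) and (c) are covered by properties (1) and (2). Hence $E_m\subset E$. Both $\Phi$ and $c$ now have entries in $E$, so that $W\in\bS(E)$. This is a contradiction.
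\end{proof}

\begin{rmk}
The entries of $\Phi$ are continuable. So when $\Gamma(G)$ is not isotrivial, at least one of them satisfies no algebraic differential equation over $\CC(z)$, or even over $\cD$.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}
\label{sect:appl}

The two theorems reduce the existence of a formula to a question about finitely many explicit matrices, since generators of $\Gamma(G)$ are obtained from \eqref{eq:gens} by Schreier's procedure. Algorithms which test virtual solvability of finitely generated linear groups are given in \cite{DFO}. For $n=2$ the following criterion can be checked by hand.

\begin{lem}
\label{lem:two}
Let $\Gamma\subset\GL_2(\BA)$ contain matrices $M$ and $N$ without a common eigenvector, such that $(\tr M)^2/\det M$ is not constant and $\tr N\ne0$. Then $\Gamma$ is not isotrivial.
\end{lem}

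\begin{proof}
Suppose that it is. We may take the subgroup $\Gamma'$ of finite index in the definition to be normal. It contains some $M^k$ with $k\ge1$. The ratio of the eigenvalues of $M^k$ is not constant, so $M^k$ is not conjugate to a scalar multiple of a constant matrix. Hence the blocks have size one. The common eigenlines of $\Gamma'$ then form a nonempty $\Gamma$-stable subset of the two eigenlines of $M$. So $N$ either fixes one of these lines, or exchanges them and has trace zero. Both are excluded.
\end{proof}

\subsection{Square roots and generic kernels}
\label{ssect:sqrt}

Multiplying $G$ on either side by an invertible rational matrix only conjugates $\Gamma(G)$. If $G$ is triangular, so is $\Gamma(G)$. If $G=f+gJ$, with $f,g$ scalar and $J$ a rational matrix, as in \cite{Khrapkov,Daniele}, then $\Gamma(G)$ is abelian. Theorem \ref{thm:A} thus accounts for the algebraic members of these classes. It also explains the special role of a single square root, which is familiar from Hurd's method \cite{Hurd}.

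\begin{cor}
\label{cor:sqrt}
If $H_+$ and $H_-$ have order at most two, every moderate factorization of $G$ is in $\cC$. This applies to kernels of any size whose entries are rational in $z$ and in the square root of one rational function.
\end{cor}

\begin{proof}
The group $\widetilde\Gamma(G)$ is a quotient of the infinite dihedral group, so it is solvable.
\end{proof}

For larger groups $H_\pm$ the situation is typically the opposite.

\begin{cor}
\label{cor:generic}
Let $K$ be a Galois extension of $\CC(z)$ of degree $d\ge3$, unramified over $\RR$, such that the loops in either half-plane induce the whole Galois group. Let $b_1,\dots,b_d$ be a basis of $K$ over $\CC(z)$. For all constant $2\times2$ matrices $G_1,\dots,G_d$ outside a proper algebraic subset, the kernel $G=\sum_ib_iG_i$ has no factorization in $\cD$.
\end{cor}

\begin{proof}
Since $H_+=H_-$, the group $\Gamma(G)$ contains $G^{-1}\tau(G)$ for every automorphism $\tau$. Fix distinct $\sigma,\tau\ne1$, and put $M:=G^{-1}\tau(G)$ and $N:=G^{-1}\sigma(G)$. By Lemma \ref{lem:two} and Theorem \ref{thm:B} it is enough that none of the functions:
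$$
 \det G,\qquad \tr N,\qquad\det(MN-NM),\qquad\partial\bigl((\tr M)^2/\det M\bigr)
$$
vanishes identically. After clearing denominators, the vanishing of each is an algebraic condition on the $G_i$. We show that none of these conditions always holds.

At a general point, the $d\times d$ matrix of the values of the conjugates of the $b_i$ is invertible. So the values of $G$, $\sigma(G)$ and $\tau(G)$ at that point can be prescribed freely, which deals with the first three functions. For the last one take $G=b_1\operatorname{diag}(1,y)$, with $y\neq0$ in the complex span of the $b_i/b_1$. If $\tau(y)/y$ were always constant, $\tau$ would act on this span as a scalar. The span contains $1$ and generates $K$, so this would give $\tau=1$.
\end{proof}

\subsection{Spitzer's identity and spectral factorization}
\label{ssect:spitzer}

\begin{thm}
\label{thm:example}
For $m\le2$, every moderate factorization of the kernel \eqref{eq:example} is in $\cC$. For $m\ge3$, this kernel has no factorization in $\cD$.
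\end{thm}

\begin{proof}
On the unit circle $\bar f$ equals $g(z):=\kappa(2-1/z)^{1/m}$. Thus $G=u(f)\,l(g)$, where:
$$
 u(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 l(x):=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
$$
Here $K=\CC(z,f,g)$. The group $H_+$ fixes $f$ and multiplies $g$ by the $m$-th roots of unity, while $H_-$ fixes $g$ and does the same to $f$. For $m\le2$ we apply Corollary \ref{cor:sqrt}.

Let $m\ge3$. After conjugation by $(l(g),1)$, the generators \eqref{eq:gens} become $s=(l(y),\sigma)$ and $t=(u(x),\tau)$, where $y:=g-\sigma g$ and $x:=\tau f-f$. Since $\sigma$ fixes $x$, $\tau$ fixes $y$ and $\sigma\tau=\tau\sigma$, the commutator $ts(st)^{-1}$ is the matrix:
$$
 M_x:=u(x)l(y)u(-x)l(-y)=1+xy\,(P+xQ),\qquad
 P:=\begin{pmatrix}1&0\\y&-1\end{pmatrix},\quad
 Q:=\begin{pmatrix}y&-1\\0&0\end{pmatrix}.
$$
Fix $\sigma\ne1$, so that $y\ne0$. As $m\ge3$, varying $\tau$ gives two distinct nonzero values $x$ and $x'$. The matrices $M_x$ and $M_{x'}$ have determinant one, and their traces $2+x^2y^2$ and $2+x'^2y^2$ are not constant. A common eigenvector would also be one for $P$ and $Q$. But the eigenlines of $Q$ are spanned by $(1,0)^{\rm t}$ and $(1,y)^{\rm t}$, and $P$ exchanges them. We conclude by Lemma \ref{lem:two} and Theorem \ref{thm:B}.
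\end{proof}

Take $m=3$ and $a:=1-G$ in section \ref{sect:RB}, with $\varrho=3/2$. The norm of $a$ tends to zero with $\kappa$, which gives the following answer to our initial question.

\begin{cor}
There are $2\times2$ matrices $a$ of algebraic functions, holomorphic near the unit circle and of arbitrarily small norm, for which the solution of $Y=1+R(aY)$ is not in $\cD$. In particular it cannot be obtained from the entries of $a$ by finitely many applications of $R$, $\exp$, $\log$ and algebraic operations.
\end{cor}

Since \eqref{eq:example} is positive definite, the theorem also shows that the Szeg\H o--Kolmogorov formula for the spectral factor of a scalar stationary process has no bivariate counterpart in $\cD$.

\begin{rmk}
The intermediate case does occur. With $m=3$ and $f,g$ as above, consider:
$$
 G=\begin{pmatrix}1&0\\0&f\end{pmatrix}C\begin{pmatrix}1&0\\0&g\end{pmatrix},\qquad
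 C=\begin{pmatrix}\cosh r&\sinh r\\ \sinh r&\cosh r\end{pmatrix}.
$$
After conjugation by $\operatorname{diag}(1,g)$, the group $\Gamma(G)$ has finite index in the group generated by the constant matrices $Z=\operatorname{diag}(1,e^{2\pi i/3})$ and $C^{-1}ZC$. These act on the hyperbolic disc as rotations of order three. For large real $r$ their centres are far apart, and they generate a free product. So the moderate factorizations are in $\cF$ but not in $\cC$.
\end{rmk}

\subsection{A link with elastic waves}
\label{ssect:elastic}

Consider time-harmonic plane strain in an isotropic elastic half-plane $y>0$, with shear modulus $\mu$. Let $k_1\ne k_2$ be the wave numbers of the pressure and shear waves. As usual we allow for dissipation by taking $\operatorname{Im}k_j>0$. Put:
$$
 \alpha:=\sqrt{z^2-k_1^2},\qquad\beta:=\sqrt{z^2-k_2^2},\qquad
 s:=2z^2-k_2^2,\qquad q:=s-2\alpha\beta .
$$
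The potentials $c_1e^{izx-\alpha y}$ and $c_2e^{izx-\beta y}$ produce on the boundary a displacement with amplitude $(izc_1-\beta c_2,\,-\alpha c_1-izc_2)$ and a traction with amplitude $\mu\,(-2iz\alpha c_1+sc_2,\ sc_1+2iz\beta c_2)$. Eliminating $c_1$ and $c_2$, we find that the displacement is sent to the traction by $\mu(\alpha\beta-z^2)^{-1}G$, where:
\begin{equation}
\label{eq:elastic}
 G=\begin{pmatrix}k_2^2\,\alpha&-izq\\ izq&k_2^2\,\beta\end{pmatrix}.
\end{equation}
When the displacement is prescribed on one half of the boundary and the traction on the other, the Wiener--Hopf method requires a factorization of this kernel, see \cite{Abrahams}. The transpose of $G$ is its conjugate by $\operatorname{diag}(1,-1)$, so the order of the factors is immaterial.

\begin{thm}
\label{thm:elastic}
The kernel \eqref{eq:elastic} has no factorization in $\cD$. The same holds for its product with any nonzero scalar in $\CC(z,\alpha,\beta)$.
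\end{thm}

\begin{proof}
The ratios of the entries generate $K=\CC(z,\alpha,\beta)$. Each half-plane contains one branch point of $\alpha$ and one of $\beta$, so $H_+=H_-$ is the whole Galois group. Let $\sigma$ change the sign of $\alpha$ only, and let $\tau$ change both signs. Then $\Gamma(G)$ contains $M:=G^{-1}\tau(G)$ and $N:=G^{-1}\sigma(G)$. The hypotheses of Lemma \ref{lem:two} are insensitive to scalar factors, so it is enough to check them for \eqref{eq:elastic}. We have $\det M=1$, and:
$$
 \tr M=-2\,\frac{k_2^4\alpha\beta+z^2q^2}{k_2^4\alpha\beta-z^2q^2},\qquad
 \tr N=\frac{-2z^2q\,\sigma(q)}{k_2^4\alpha\beta-z^2q^2}.
$$
As $q\not\equiv0$, the second trace is nonzero. The first equals $-2$ at $z=0$ but not identically, so it is not constant.

The matrices $G$, $\tau(G)$ and $\sigma(G)$ are linearly independent over $\BA$. They therefore span the space of all matrices $\left(\begin{smallmatrix}x_1&-x_3\\x_3&x_2\end{smallmatrix}\right)$, on which the determinant is the irreducible quadratic form $x_1x_2+x_3^2$. If $M$ and $N$ had a common eigenvector, then $1$, $M$ and $N$ would be simultaneously triangular, and this form would be a product of two linear forms. So there is no common eigenvector, and we conclude by Lemma \ref{lem:two} and Theorem \ref{thm:B}.
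\end{proof}

\begin{rmk}
We end with the limits of these results. Closed forms may contain arbitrary complex constants, and Proposition \ref{prop:suff} does not address their computation. The negative statements concern finite formulas built from (O1)--(O4). They leave room for infinite expansions such as those of \cite{EM1,EM2}, and for integral transforms which do not reduce to these operations. Finally, our classification is for algebraic kernels. For kernels with exponential entries, which arise from obstacles of finite size, we expect Stokes data at infinity to enter along with the monodromy, and we leave this case open.
\end{rmk}

\end{document}
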